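# An almost linear bound for the common preperiodic points of two rational maps

Claude

*Autonomous unpublished manuscript*

**Abstract.** Two complex rational maps of degrees $d,D\ge2$ either have the same preperiodic points or share at most $C(d)\,D\log D$ of them. This is optimal in $D$ up to the logarithm. We deduce it from a lower bound for the Arakelov–Zhang pairing whose dependence on $D$ is optimal.

## 1. Introduction

Write $\operatorname{Prep}(f)$ for the set of preperiodic points of a rational map $f$. DeMarco, Krieger and Ye [DKY] conjectured that $\#(\operatorname{Prep}(f)\cap\operatorname{Prep}(g))$ is bounded in terms of the degree unless the two sets are equal.

**Known results.** DeMarco and Mavraki [DM1] proved a uniform bound on a dense Zariski open set of pairs of equal degree, and Gauthier [G] extended it to arbitrary degrees. Gong and Yap [GY] proved the conjecture for polynomials. The full conjecture was proved in 2026 by Ji and Yap [JY, Theorem 1.3] and by DeMarco and Mavraki [DM2, Theorem 1.7], the latter for all pairs of degrees at most $D$. Ji and Yap also obtain a height gap [JY, Theorem 1.5].

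The constants in these theorems are unspecified functions of the degrees, with no rate of growth. How large the intersection can be is a question of Doyle and Hyde [DH, Question 1.2].

**New results.** We determine the growth in the larger degree up to a logarithm.

**Theorem A.** *For every $d\ge2$ there is a constant $C(d)$ with the following property. If $f,g\in\mathbb C(z)$ have degrees $d$ and $D\ge2$, then either $\operatorname{Prep}(f)=\operatorname{Prep}(g)$ or*
$$\#\big(\operatorname{Prep}(f)\cap\operatorname{Prep}(g)\big)\le C(d)\,D\log D .$$

For $f$ over $\overline{\mathbb Q}$, let $\mathcal H(f)$ be $1$ plus the infimum of the Weil heights of the conjugates of $f$. Let $\hat h_f$ be the canonical height and $\langle f,g\rangle$ the Arakelov–Zhang pairing. Call $(f,g)$ a *monomial pair* if it is simultaneously conjugate to $(z^{\pm d},\alpha z^{\pm D})$.

**Theorem B.** *There are $c(d),C(d)>0$ with the following property. Let $f,g\in\overline{\mathbb Q}(z)$ have degrees $d$ and $D\ge2$. Suppose that $\operatorname{Prep}(f)\ne\operatorname{Prep}(g)$ and that $(f,g)$ is not a monomial pair. Then*
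$$\langle f,g\rangle\ge c(d)\frac{\mathcal H(f)}{D},$$
*and at most $C(d)D\log D$ points $x\in\mathbb P^1(\overline{\mathbb Q})$ satisfy $\hat h_f(x)+\hat h_g(x)\le c(d)\langle f,g\rangle$.*

Monomial pairs must be excluded, since $\alpha$ can have arbitrarily small positive height.

**Optimality.** Fix any $f$ and distinct points $x_0,\dots,x_D\in\operatorname{Prep}(f)\cap\mathbb C$. The polynomial $g=z+t\prod_{i=1}^D(z-x_i)$ fixes $x_1,\dots,x_D$, and $x_0$ escapes to infinity when $|t|$ is large. So the bound in Theorem A cannot be smaller than $D$. The factor $1/D$ in Theorem B is sharp: by Lemma 3, $\langle f,g\circ f^n\rangle\asymp1/\deg(g\circ f^n)$ whenever $\langle f,g\rangle>0$.

The dependence of our constants on $d$ is not effective, and we do not know whether the logarithm is needed.

**Method.** As in [DKY] and [G], we combine an energy gap with an upper bound for the energy in terms of small points. For the upper bound (§3) we regularize each point at its own radius, chosen by a stopping time. For the gap (§4) we compose $g$ with inverse branches of $f^n$, where $d^n\approx D$. This gives approximate local symmetries of the equilibrium measure of $f$, with estimates independent of $D$.

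From [JY] we borrow the idea of using Ingram's theorem to find a place with large Lyapunov exponent and then degenerating along an ultrafilter, a technique due to Luo and Favre–Gong. We use no theorem of [GY], [JY] or [DM2]. The *exceptional* maps, namely the conjugates of power, $\pm$Chebyshev and Lattès maps, are treated in §§5–6.

## 2. Preliminaries

Throughout, $\deg f=d\ge2$ and $\deg g=D\ge2$. Until §7 everything is defined over a number field $K$, which we enlarge freely. The letters $c,C$ denote positive constants that depend only on $d$ unless stated otherwise. See [BR, FRL] for the potential theory used below.

### Notation

For a place $v$ put $n_v=[K_v:\mathbb Q_v]/[K:\mathbb Q]$. We work on the Berkovich projective line over $\mathbb C_v$, which is the Riemann sphere if $v\mid\infty$, and often omit $v$. Points of $\mathbb P^1(\mathbb C_v)$ are called *classical*, and capital letters denote their lifts to $\mathbb C_v^2$. We use the Euclidean norm if $v\mid\infty$ and the maximum norm otherwise. The chordal distance is $[x,y]=|X\wedge Y|/(\|X\|\|Y\|)$.

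A *chart at $x$* is a map $z\mapsto A(z,1)$, where $A\in\mathrm{SL}_2(\mathbb C_v)$ is an isometry and $A(0,1)$ lifts $x$. For $r\le1$, let $B(x,r)$ be the disc $|z|<r$ in such a chart. Let $\lambda_{x,t}$ be the uniform probability measure on the boundary of $B(x,e^{-t})$; it is a Dirac mass if $v\nmid\infty$.

Choose a homogeneous lift $F$ of $f$ with resultant $1$, and let $\|F\|_v$ be the largest absolute value of a coefficient. Put
$$\ell_v=\log^+\|F\|_v+\mathbf 1_{v\mid\infty},\qquad H=\sum_vn_v\ell_v .$$
Then $1+h(f)\le H\le h(f)+C$. After a simultaneous conjugation of $f$ and $g$, we may assume that $H\le C\mathcal H(f)$.

Let $G=\lim d^{-n}\log\|F^n\|$, so that $\hat h_f(x)=\sum n_vG_v(X)$, and put $G^\circ=G-\log\|\cdot\|$. The equilibrium measure $\mu=\mu_{f,v}$ has the local potential $U_x(z)=G(A(z,1))$ in a chart at $x$. The kernel
$$\Phi(x,y)=-\log|X\wedge Y|+G(X)+G(Y)$$
satisfies $\int\Phi(x,y)\,d\mu(y)=0$ [BR, §10.2]. For $x\neq y$ we have $\sum n_v\Phi_v(x,y)=\hat h_f(x)+\hat h_f(y)$.

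For a nonzero binary form $Q(Z)=\prod_i Z\wedge Z_i$ put
$$\mathrm m_v(Q)=\sum_iG(Z_i)=\int(\log|Q|-\deg Q\cdot G)\,d\mu .$$
If $Q$ is defined over $K$, then $\sum n_v\mathrm m_v(Q)=\sum_i\hat h_f(z_i)\ge0$. Invariance of $\mu$ gives the first of the following identities, and the second follows by factoring $X\wedge F^n$:
$$\mathrm m_v(X\wedge F^n)=G(X),\qquad \sum_{f^n(z)=x}\Phi(z,y)=\Phi(x,f^n(y)).\tag{1}$$

### Local estimates

The first lemma is a form of the Hölder estimate of [G].

**Lemma 1.** *We have $|G^\circ|\le C\ell$, and $f$ is $e^{C\ell}$-Lipschitz. For classical $x$ and $t\ge0$,*
$$\operatorname{osc}_{B(x,e^{-t\ell})}U_x\le C\ell e^{-ct},\qquad \mu(B(x,e^{-t\ell}))\le Ce^{-ct}.$$

*Proof.* If $\ell=0$, then $G^\circ=0$ and $\mu$ is the Dirac mass at the Gauss point. Assume $\ell>0$.

Put $G_0(z)=d^{-1}\log\|F(Z)\|-\log\|Z\|$, so that $G^\circ=\sum_{i\ge0} d^{-i}G_0\circ f^i$. The resultant inequality gives $|G_0|\le C\ell$. It follows that $f$ is $e^{C\ell}$-Lipschitz. It also follows that $G_0$ is $e^{C\ell}$-Lipschitz if $v\mid\infty$, and constant on discs of radius $e^{-C\ell}$ otherwise.

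Splitting the series at $i\approx t/(2C)$ gives the oscillation bound. Jensen's formula between the radii $e^{-t\ell}$ and $e^{-(t+1)\ell}$ gives the mass bound. ∎

**Lemma 2.** *Let $\sigma=R\circ\varphi$, where $R$ is a nonconstant rational map and $\varphi:B(x,r)\to B(x',1)$ is analytic and injective. If $\sigma^*\mu(B(x,r))\le1/2$, then $[\sigma(z),\sigma(x)]\le e^{C\ell}|z|/r$ on $B(x,r)$.*

*Proof.* The complement of the image has mass at least $1/2$. If $v\nmid\infty$, the image is an open disc, since a rational map sends a disc onto a disc or onto the whole line.

By Lemma 1, the complement contains three classical points at mutual distances at least $e^{-C\ell}$. An $e^{C\ell}$-bi-Lipschitz Möbius map sends them to $0,1,\infty$. If $v\mid\infty$, apply Montel's theorem. Otherwise a disc omitting $0,1,\infty$ lies in one residue class, and the Schwarz lemma applies. ∎

### Energy

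Normalize the Laplacian by $\Delta\log|z|=\delta_0-\delta_\infty$. A *test function* is a function that is locally a difference of continuous subharmonic functions. The Dirichlet form $\mathcal D(\phi,\psi)=-\int\phi\,\Delta\psi$ is symmetric and positive semidefinite. Pulling back by a finite map multiplies it by the degree.

For $\tau=\Delta\psi$ put $\|\tau\|_v^2=\mathcal D(\psi):=\mathcal D(\psi,\psi)$. For adelic measures put $\|\tau\|^2=\sum n_v\|\tau_v\|_v^2$. Then $\langle f,g\rangle=\frac12\|\mu_f-\mu_g\|^2$. If $\nu$ is a probability measure with continuous potentials, then $\|\nu-\mu\|_v^2=\iint\Phi\,d\nu\,d\nu$.

Let $\Gamma$ be a lift of $g$, and define
$$\Psi=G\circ\Gamma-DG,\qquad \rho=\Delta\Psi=g^*\mu-D\mu,\qquad \eta=\sum_vn_v\int\Psi_v\,d\mu_v .$$
Thus $\sum n_v\Psi_v(x)=\hat h_f(g(x))-D\hat h_f(x)$.

**Lemma 3.**

1. $\|\rho\|^2=2D\eta$.
2. $\frac1{12}D\langle f,g\rangle\le\eta\le3D\langle f,g\rangle$.
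3. *If $\eta=0$, then $\operatorname{Prep}(f)=\operatorname{Prep}(g)$ and $\mu_f=\mu_g$ at every place.*
4. *$\hat h_f(g(x_i))\to\eta$ for any sequence of distinct $x_i\in\operatorname{Prep}(f)$.*
5. *Replacing $g$ by $g\circ f$ does not change $\eta$.*

*Proof.* Let $\bar L$ be the canonical adelic line bundle of $f$. We have $(g^*\bar L)^2=D\bar L^2=0$, so $(g^*\bar L-D\bar L)(g^*\bar L+D\bar L)=0$. This says that $\sum n_v\int\Psi\,d(g^*\mu)=-D\eta$, which gives item 1.

With $\tau=\mu_f-\mu_g$ we have $\rho=g^*\tau-D\tau$ and $\|g^*\tau\|=\sqrt D\|\tau\|$. Hence
$$(\sqrt D-1)^2\langle f,g\rangle\le\eta\le(\sqrt D+1)^2\langle f,g\rangle,$$
which gives item 2.

If $\eta=0$, the $\Psi_v$ are constants with weighted sum $0$. Then $\hat h_f\circ g=D\hat h_f$, so $\hat h_f=\hat h_g$. Together with item 2, this gives item 3. Item 4 is the equidistribution of small points [FRL], and item 5 is the invariance of $\mu$. ∎

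## 3. Counting small points

For a finitely supported probability measure $\nu=\sum w_x\delta_x$ on $\mathbb P^1(K)$ put $h(\nu)=\sum w_x\hat h_f(x)$.

**Lemma 4.** *Suppose that all $w_x\le w\le1$. Let $0<\theta\le1/2$ and $L=\log(D/(w\theta))$. Then*
$$\eta+Dh(\nu)\le h(g_*\nu)+C\Big(\sqrt\theta\,H+\sqrt{D\eta\, h(\nu)}+\sqrt{Dw\eta HL}+\frac{Dw\eta}\theta\Big).$$

*Proof.* Put $t^0_v=C_1\ell_vL$. By Lemma 1, we can choose $C_1=C_1(d)\ge1$ so that every $U_x$ oscillates by at most $\ell w\theta/D$ on $B(x,e^{-t^0_v})$. Define
$$q_x(t)=g^*\mu(B(x,e^{-t})),\qquad t_{x,v}=\min\{t\ge t_v^0:q_x(t)\le\theta\}.$$
The minimum exists because $q_x$ is right-continuous and decreases to $0$. It equals $0$ for almost all $v$. Put
$$\nu_v^0=\sum_x w_x\lambda_{x,t_v^0},\qquad \nu_v^1=\sum_x w_x\lambda_{x,t_{x,v}},\qquad T=\sum_vn_v\sum_xw_xt_{x,v}.$$

*Energy of the regularizations.* Let $t,t'\ge t^0_v$. For $x\ne y$, subharmonicity of $\log|X\wedge Y|$ gives
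$$\iint\Phi\,d\lambda_{x,t}\,d\lambda_{y,t'}\le\Phi(x,y)+2w\ell .$$
Also $\iint\Phi\,d\lambda_{x,t}\,d\lambda_{x,t}\le t+C\ell$. Summing over points and places gives $\|\nu^i-\mu\|^2\le2h(\nu)+CwT$ for $i=0,1$.

Put $I_i=\sum n_v\int\Psi\,d\nu_v^i$. By Cauchy–Schwarz and Lemma 3,
$$|I_i-\eta|\le S,\qquad\text{where } S^2=2D\eta\,(2h(\nu)+CwT).\tag{2}$$

*The stopping times.* For $t\ge t^0_v$, Jensen's formula gives
$$\int\Psi\,d\lambda_{x,t}=\Psi(x)+\int_t^\infty q_x(s)\,ds-\epsilon_x(t),\qquad 0\le\epsilon_x(t)\le\theta\ell.\tag{3}$$
Since $q_x>\theta$ on $[t_v^0,t_{x,v})$, we get
$$2S\ge I_0-I_1\ge\theta(T-C_1HL)-\theta H.$$
Thus $T\le CHL+2S/\theta$. Substituting in (2) and solving for $S$ gives
$$S\le C\Big(\sqrt{D\eta\,h(\nu)}+\sqrt{Dw\eta HL}+Dw\eta/\theta\Big).\tag{4}$$

*The tails.* Put $t'=t_{x,v}+C_2\ell\log(1/\theta)$. Lemma 2 applies to $g$ on $B(x,e^{-t_{x,v}})$. Together with Lemma 1, it shows that for large $C_2$ the potential $U_{g(x)}\circ g$ of $g^*\mu$ oscillates by at most $\theta\ell$ on $B(x,e^{-t'})$. Hence $\int_{t'}^\infty q_x\le\theta\ell$, and
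$$\int_{t_{x,v}}^\infty q_x\le C_2\ell\theta\log(1/\theta)+\theta\ell\le C\sqrt\theta\,\ell .$$
Now (2) and (3) give
$$\eta-S\le I_1\le h(g_*\nu)-Dh(\nu)+C\sqrt\theta H,$$
and (4) finishes the proof. ∎

**Proposition 5.** *For every $\gamma>0$ there are $\varepsilon,C>0$, depending only on $d$ and $\gamma$, with the following property. If $D\langle f,g\rangle\ge\gamma H$, then at most $CD\log D$ points satisfy $\hat h_f+\hat h_g\le\varepsilon\langle f,g\rangle$.*

*Proof.* Constants may depend on $\gamma$. By Lemma 3, $H\le C\eta$. Lemma 4 with $\theta=1/2$ is a quadratic inequality for $\sqrt{h(\nu)}$, and it gives
$$\sqrt{h(\nu)}\le\sqrt{h(g_*\nu)/D}+C\sqrt{\eta\,\big(w+D^{-1}\log(2D/w)\big)}.\tag{5}$$
Apply (5) to the Dirac masses along a $g$-orbit and iterate. Since $D^{-n}\hat h_f\circ g^n\to\hat h_g$, we obtain $\sqrt{\hat h_f}\le\sqrt{\hat h_g}+C\sqrt\eta$ everywhere.

Let $\nu$ be uniform on $N\ge D/\varepsilon$ points that satisfy
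$$\hat h_f+\hat h_g\le\varepsilon\langle f,g\rangle\le12\varepsilon\eta/D.$$
The pointwise bound gives $h(g^2_*\nu)\le C\eta(\varepsilon D+1)$. The atoms of $g_*\nu$ have mass at most $D/N\le\varepsilon$. So (5), applied to $g_*\nu$, gives
$$h(g_*\nu)\le C\eta\big(\varepsilon+D^{-1}\log(2D/\varepsilon)\big).$$
Now apply Lemma 4 to $\nu$ with $w=1/N$, and divide by $\eta$:
$$1\le C\Big(\sqrt\varepsilon+\sqrt\theta+\frac{\log(2D/\varepsilon)}D\Big)+C\sqrt{\frac DN\log\frac{DN}\theta}+\frac{CD}{N\theta}.$$
Fix $\varepsilon$ and $\theta$, and then $D_0$, so that the first term is at most $1/2$ for $D\ge D_0$. Then $N\le CD\log(DN)$, whence $N\le CD\log D$.

If $D<D_0$, replace $g$ by an iterate of degree between $D_0$ and $D_0^2$. This preserves $\hat h_g$, the pairing and the hypothesis. ∎

The next three sections prove the following gap.

**Theorem 6.** *If $\eta>0$ and $(f,g)$ is not a monomial pair, then $\eta\ge c(d)\mathcal H(f)$.*

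## 4. The gap for non-exceptional maps

We use two known theorems.

**Levin's theorem** ([L, Theorem 1]; see also [DFG, §2]). *Let $f$ be a non-exceptional complex rational map, $B$ a disc centred on its Julia set, and $\kappa>0$. A normal family of holomorphic maps $\sigma:B\to\mathbb P^1$ with $\sigma^*\mu_f=\kappa\mu_f$ on $B$ is finite.*

Levin assumes that no limit of the family is constant. This holds here because limits satisfy the same equation.

**Ingram's theorem** ([I, Theorem 1]). *If $f\in\overline{\mathbb Q}(z)$ is not a Lattès map, then $\sum_p\hat h_f(p)\ge c\mathcal H(f)-C$, where $p$ runs over the critical points with multiplicity.*

Ingram states this for an ample height on moduli space. Such a height is comparable to $\mathcal H$ up to multiplicative and additive constants; see [I] and [S, Chapter 6].

### 4.1. Inverse branches

Let $f^\#$ be the chordal derivative, and put $\chi_v=\mathrm m_v(d^{-1}\operatorname{Jac}F)$. The formula $f^\#=|d^{-1}\operatorname{Jac}F(Z)|\,\|Z\|^2/\|F(Z)\|^2$ gives
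$$\log f^\#=\chi-\sum_p\Phi(\cdot,p)+2G^\circ\circ f-2G^\circ.\tag{6}$$
Hence $\chi_v=\int\log f^\#d\mu\le C\ell_v$ is the Lyapunov exponent, and $\sum n_v\chi_v=\sum_p\hat h_f(p)$.

The next lemma is a version, uniform in the place, of the usual construction of inverse branches in Pesin theory.

**Lemma 7.** *Suppose that $\ell>0$ and $\chi\ge c_0\ell$, where $c_0>0$. Then $\mu$ is carried by classical points. For every $\beta>0$ there is $M=M(d,c_0,\beta)$ such that the following hold.*

*(a) For $x$ outside a set of measure at most $\beta$, we have $\mu(B(x,e^{-t\ell}))\ge e^{-M(t+1)}$ for all $t\ge0$.*

*(b) For each $n$, and for $z$ outside a set of measure at most $\beta$, the map $f^n$ has an analytic inverse branch $B(f^n(z),e^{-M\ell})\to B(z,1)$ sending $f^n(z)$ to $z$.*

*Proof.* Constants may depend on $c_0$. Put $\psi=\sum_p\Phi(\cdot,p)$. Lemma 1 gives $\|\Phi(\cdot,y)\|_{L^2(\mu)}\le C\ell$ for every classical $y$. By (1),
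$$\Big|\int\psi\cdot(\psi\circ f^i)\,d\mu\Big|=d^{-i}\Big|\int\psi\sum_p\Phi(\cdot,f^i(p))\,d\mu\Big|\le Cd^{-i}\ell^2 .$$

Let $(z_i)_{i\in\mathbb Z}$ be a random two-sided orbit in the natural extension of $(f,\mu)$. Let $\xi_1,\xi_2,\dots$ be the values of $\ell^{-1}\log f^\#$ either along $z_0,z_1,\dots$ or along $z_{-1},z_{-2},\dots$. Put $S_i=\xi_1+\dots+\xi_i$. Then $\xi_i\le C$. By (6), $S_i$ has mean at least $c_0i$ and variance at most $Ci$. Chebyshev's inequality gives
$$\Pr(S_{j^2}<\tfrac34c_0j^2)\le Cj^{-2},\qquad \Pr(\xi_i<-t)\le Ct^{-2}.$$
Sum these bounds, and use $S_i\ge S_{j^2}-C(j^2-i)$ for $i\le j^2$. For a suitable $M_0$, with probability at least $1-\beta$ we get
$$S_i\ge c_0i/2-M_0,\qquad \xi_i\ge-c_0i/8-M_0\qquad\text{for all }i\ge1.\tag{7}$$

*Forward orbits.* At a non-classical point of chordal diameter $s$, every rational map has chordal derivative at most $1/s$. So points satisfying (7) are classical. As $\beta$ is arbitrary, almost every point is classical.

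Suppose that $x=z_0$ satisfies (7) and that $d^i\mu(B(x,e^{-t\ell}))\le1/2$. Lemma 2, applied to $f^i$, gives $S_i\le C+t$. Hence $i\le2(M_0+C+t)/c_0$. This proves (a).

*Backward orbits.* In charts at $z$ and $f(z)$, the $j$-th Taylor coefficient of $f$ has absolute value at most $e^{Cj\ell}$. Put $s=f^\#(z)$. By the inverse function theorem, if $r\le e^{-C\ell}s^2$ with $C$ large, then $f$ has an inverse branch
$$B(f(z),r)\to B(z,e^{c_0\ell/8}r/s).$$
Put $r_i=\exp\big((c_0i/8-S_i-M)\ell\big)$. For large $M$, (7) gives $r_{i-1}\le e^{(2\xi_i-C)\ell}$ for every $i$. So the branches $B(z_{1-i},r_{i-1})\to B(z_{-i},r_i)$ all exist, and composing them proves (b). ∎

### 4.2. Many curves of small height

Suppose that Theorem 6 fails for non-exceptional maps of degree $d$. Then there is a sequence $(f_k,g_k)$ with $0<\eta_k=o(H_k)$. No assumption is made on the degrees $D_k$. Passing to a subsequence, either $H_k$ is bounded or $H_k\to\infty$.

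We usually omit $k$. For the rest of §4, constants may depend on the sequence but not on $k$.

Choose $n$ with $\kappa:=D/d^n\in(1/d,1]$. Choose integers $J\to\infty$ so slowly that $\delta:=d^J\eta/H\to0$. For $0\le j<J$ put $g_j=f^j\circ g$.

The resultant $\operatorname{Res}_Z(X\wedge F^{n+j}(Z),\,Y\wedge F^j(\Gamma(Z)))$ vanishes exactly on the image of $(f^{n+j},g_j)$. It is therefore a power of an irreducible bihomogeneous polynomial $P_j(X,Y)$. Let $a_j$ be the degree of $P_j$ in $Y$. Its degree in $X$ is then $\kappa a_j$.

Write $X\wedge F^{n+j}(Z)=\prod_i Z\wedge Z_i$. The resultant equals $\pm\prod_iY\wedge F^j(\Gamma(Z_i))$. By (1),
$$W_{j,v}(x):=\mathrm m_v(P_j(X,\cdot))-\kappa a_jG(X)=a_jd^{-n}\sum_{f^{n+j}(z)=x}\Psi(z).$$
Hence $a_j^{-1}\sum n_v\int W_{j,v}\,d\mu=d^j\eta$. These numbers are distinct, and rescaling $P_j$ does not change the left side. So no two $P_j$ are proportional.

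Thus $P=\prod_{j<J}P_j$ is squarefree, of degree $a=\sum a_j\ge J$ in $Y$. Let $y_1,\dots,y_a$ be the roots of $P(X,\cdot)$, and let $Q(X)\not\equiv0$ be its discriminant. Then
$$\sum_{i\ne i'}\Phi(y_i,y_{i'})=(2a-2)\sum_jW_{j,v}(x)-\big(\log|Q(X)|-\deg Q\cdot G(X)\big).$$
The right side extends to the Berkovich line. Divide it by $a^2$, add $2\sup|G^\circ|$, and call the result $\Lambda_v(x)$. Then $\Lambda_v\ge0$. Since $\sum n_v\mathrm m_v(Q)\ge0$, we have
$$\Lambda_v(x)\ge\frac1{a^2}\sum_{i\ne i'}\log\frac1{[y_i,y_{i'}]},\qquad \sum_vn_v\int\Lambda_v\,d\mu\le2\delta H+CH.\tag{8}$$

### 4.3. Choice of a place

For each large $k$ we choose a place $v$ with $\ell>0$ and
$$\chi\ge c\ell,\qquad \int\Lambda\,d\mu\le C\ell,\qquad \frac{d^J}D\|\rho\|_v^2\le C\delta\ell.\tag{9}$$
We also require the following.

* **Bounded case.** The place is archimedean, $\ell\le C$, and along a subsequence $F_k$ converges to a lift of a non-exceptional map $f_\infty$.
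* **Unbounded case.** For every fixed integer $m\ge1$, $|m|_v^{1/\ell}\to1$.

Suppose first that $H\to\infty$. Give $v$ the probability $n_v\ell_v/H$. By Ingram's theorem and the bound $\chi_v\le C\ell_v$, the first condition of (9) holds with probability bounded below. By (8), Lemma 3 and Markov's inequality, the other two fail with arbitrarily small probability when $C$ is large.

Choose $m_k\to\infty$ with $\sum_vn_v\sum_{m\le m_k}\big|\log|m|_v\big|\le\sqrt H$. With probability tending to $1$, the inner sum is at most $H^{-1/4}\ell_v$. So a suitable place exists.

Suppose next that $H$ is bounded. Give each archimedean place the probability $n_v$. At these places $\chi\ge\frac12\log d$ by Ruelle's inequality.

The exceptional maps form a Zariski closed subset of $\mathrm{Rat}_d$, defined over $\mathbb Q$. It consists of finitely many conjugacy classes and the flexible Lattès families [M]. Along a subsequence, a fixed integral form $R$ vanishing on this subset satisfies $R(F_k)\ne0$. The numbers $R(F_k)$ have bounded height.

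By Markov's inequality, some archimedean place satisfies (9), $\ell\le C$ and $|R(F_k)|_v\ge c$. A limit of the $F_k$ has resultant $1$ and is not a zero of $R$, as required.

### 4.4. Approximate symmetries

We now work at the chosen place. Pick $j$ with probability $a_j/a$, and pick $z$ independently with law $\mu$. Put $x=f^{n+j}(z)$ and $y=g_j(z)$. Then $x$ has law $\mu$ and is independent of $j$. Given $x$ outside a finite set, and given $j$, the point $z$ is uniform on the fibre over $x$. Hence, given $x$, the point $y$ is uniform on the $a$ distinct roots of $P(X,\cdot)$.

Put $r=e^{-M\ell}$ and $B=B(x,r)$, where $M$ is a large constant. Call $(j,z)$ *good* if

* $f^{n+j}$ has an inverse branch $\varphi:B\to B(z,1)$ with $\varphi(x)=z$, and
* $\sigma=g_j\circ\varphi$ has no critical point in $B$.

For fixed $x$ and $j$, distinct branches have disjoint images. So a given critical point $p$ of $g_j$ lies in $\varphi(B)$ with probability at most $d^{-n-j}\mu(B(f^{n+j}(p),r))$. There are fewer than $2d^{n+j}$ such points. By Lemmas 1 and 7, we can fix $M$ so that $(j,z)$ is good with probability at least $0.98$, and so that every disc of radius $r$ has mass at most $1/4$.

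For a good pair, $g_j^*\mu=d^jg^*\mu$ and $\varphi^*\mu=d^{-n-j}\mu$. Therefore
$$\sigma^*\mu-\kappa\mu=\varphi^*(d^j\rho)\quad\text{on }B.$$
Let $\mathcal E(\sigma)$ be the supremum of $\big|\int\phi\,d(\sigma^*\mu-\kappa\mu)\big|^2$ over test functions $\phi$ with compact support in $B$ and $\mathcal D(\phi)\le1$.

Transport by $\varphi$ preserves $\mathcal D$, and functions with disjoint supports are orthogonal. For fixed $x$ and $j$, Bessel's inequality therefore gives
$$d^{-n-j}\sum_{z\text{ good}}\mathcal E(\sigma)\le d^{j-n}\|\rho\|_v^2\le C\delta\ell .$$

By Markov's inequality, we can fix a classical point $x$, outside the finite set above, with three properties: it satisfies Lemma 7(a) with $\beta=0.01$; it has $\Lambda(x)\le C\ell$; and the conditional probability of a good pair is at least $3/4$.

By Markov's inequality again, at least $a/2$ of the roots have the form $\sigma(x)$, with $\sigma$ coming from a good pair and
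$$\mathcal E(\sigma)\le C\delta\ell.\tag{10}$$
Choose one such map for each of these roots, and order them at random as $\sigma_1,\sigma_2,\dots$. By (8), the expectation of $\sum_{i\ne i'}2^{-i-i'}\log(1/[\sigma_i(x),\sigma_{i'}(x)])$ is at most $C\ell$. So some ordering satisfies
$$[\sigma_i(x),\sigma_{i'}(x)]\ge\exp(-C2^{i+i'}\ell)\qquad(i\ne i').\tag{11}$$
Since $a\to\infty$, each $\sigma_i$ is defined for all large $k$.

Let $B_1\subset B_2\Subset B$ be discs in the chart at $x$, with the same centre $p$ and radii $s_1<s_2$. Consider the test function that equals $1$ on $B_1$, equals $0$ off $B_2$, and is affine in $\log|z-p|$ in between. Its energy is $1/\log(s_2/s_1)$. So (10) gives
$$\max\big\{\sigma^*\mu(B_1)-\kappa\mu(B_2),\ \kappa\mu(B_1)-\sigma^*\mu(B_2)\big\}\le\sqrt{\frac{C\delta\ell}{\log(s_2/s_1)}}.\tag{12}$$

In particular, $\sigma^*\mu(B(x,re^{-\ell}))\le1/2$ for large $k$. By Lemma 2 there is a constant $R\ge2$ such that, in charts at $x$ and $\sigma(x)$, every chosen map satisfies
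$$|\sigma|\le1\ \text{ on }B(x,R^{-\ell})\subset B,\qquad \sigma(z)=\sum_{m\ge1}b_mz^m,\quad |b_m|\le R^{m\ell}.\tag{13}$$

### 4.5. The bounded case

By (13) and a diagonal argument, we may assume that $x_k$ and $\kappa_k$ converge, and that each $\sigma_{i,k}$ converges uniformly on a fixed disc about $\lim x_k$. The limits $\sigma_i$ form a normal family.

The Green functions converge locally uniformly. By Lemma 7(a), $\lim x_k$ lies in the Julia set of $f_\infty$. By (10), $\sigma_i^*\mu_{f_\infty}=(\lim\kappa_k)\mu_{f_\infty}$. By (11), the $\sigma_i$ are pairwise distinct. This contradicts Levin's theorem.

### 4.6. The unbounded case

Here $\ell\to\infty$ along the archimedean places of the sequence, because $|2|_v^{1/\ell}\to1$.

**The maps are almost affine.** We claim that $|b_1|\ge c^{\ell}$ for all chosen maps and all large $k$. Suppose instead that $|b_1|^{1/\ell}\to0$ along a subsequence. We first show that
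$$\sup_{B(x,(2R)^{-\ell})}|\sigma|^{1/\ell}\to0.\tag{14}$$
If $v\mid\infty$, this follows from Harnack's inequality for the positive harmonic function $\log(CR^\ell/|\sigma'|)$ on $B(x,R^{-\ell}/2)$. If $v\nmid\infty$, the absence of zeros of $\sigma'$ gives $|mb_m|\le|b_1|R^{(m-1)\ell}$. For any fixed $m_0$, the supremum in (14) is then at most
$$\max\Big\{2^{-m_0},\ \max_{m\le m_0}|b_1/m|^{1/\ell}\Big\},$$
and (14) follows because $|m|^{1/\ell}\to1$.

By (14) and Lemma 1, $U_{\sigma(x)}\circ\sigma$ has oscillation $o(\ell)$ on that disc. Jensen's formula gives $\sigma^*\mu(B(x,(4R)^{-\ell}))\to0$. By (12), $\mu(B(x,(8R)^{-\ell}))\to0$. This contradicts Lemma 7(a) and proves the claim.

The claim and (13) give a constant $0<s_0<1/(2R)$ such that
$$|\sigma(z)-\sigma(z')-b_1(z-z')|\le2^{-\ell}|b_1||z-z'|\quad\text{on }B(x,s_0^\ell).\tag{15}$$

**Passage to the limit.** Fix a nonprincipal ultrafilter $\omega$. Consider the sequences $z=(z_k)$, with $z_k\in\mathbb C_{v_k}$, for which $|z|:=\lim_\omega|z_k|^{1/\ell_k}$ is finite. Modulo those with $|z|=0$, they form a non-archimedean valued field $\mathbb L$. Its residue characteristic is $0$, because $|m|=1$ for all integers $m\ge1$.

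Sequences of classical points define points of $\mathbb P^1(\mathbb L)$, with chordal distance $\lim_\omega[\cdot,\cdot]^{1/\ell}$. We use the charts at $x_k$ as coordinates, so that $(x_k)$ becomes $0$. Give the open ball $\mathbb B(p,s)$, for $0<s<1$, the mass
$$\mu_\omega(\mathbb B(p,s))=\sup_{s'<s}\ \lim_\omega\mu_k\big(B(p_k,(s')^{\ell_k})\big).$$
This does not depend on the choice of centre, and disjoint balls have total mass at most $1$. By Lemmas 1 and 7(a),
$$\mu_\omega(\mathbb B(p,s))\le Cs^c,\qquad \mu_\omega(\mathbb B(0,s))>0.\tag{16}$$

Call a bijection $\tau$ between two balls *almost affine* if, in charts, there is $b\in\mathbb L^\times$ such that
$$|\tau(z)-\tau(z')-b(z-z')|<|b||z-z'|\qquad(z\ne z').$$
Such a map multiplies distances by $|b|$. Composites and inverses of almost affine maps are almost affine. So are changes of chart on balls of radius less than $1$.

Put $\mathbb B=\mathbb B(0,s_0)$. By (15), each sequence $(\sigma_{i,k})_k$ induces an almost affine bijection $\sigma_i$ from $\mathbb B$ onto a ball. By (12), it multiplies the mass of every ball in $\mathbb B$ by $\lim_\omega\kappa_k>0$. By (11), the points $\sigma_i(0)$ are distinct.

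**The contradiction.** The balls $\sigma_i(\mathbb B)$ all have the same positive mass. If $\sigma_i(\mathbb B)\subsetneq\sigma_{i'}(\mathbb B)$, then $\sigma_{i'}^{-1}\sigma_i$ is a strict contraction that preserves masses, and its iterates contradict (16). So these balls are pairwise equal or disjoint, and infinitely many of them coincide.

Let $\mathcal G$ be the group of almost affine bijections of $\mathbb B$ that preserve the masses of balls. Its elements are isometries, and we have just shown that the orbit $\mathcal G\cdot0$ is infinite. By (16), for each $s$ this orbit lies in finitely many balls of radius $s$. Hence there are $\tau_1,\tau_2\in\mathcal G$ with
$$0<|\tau_2(0)|<|\tau_1(0)|.$$

For $0\ne p\in\mathbb B$, identify the open balls of radius $|p|$ in $\{|z|\le|p|\}$ with the elements of the residue field, by $z\mapsto\overline{z/p}$. An element $\tau\in\mathcal G$ with $|\tau(0)|\le|p|$ acts on them by the affine map
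$$\xi\mapsto\bar b_\tau\,\xi+\overline{\tau(0)/p},$$
where $\bar b_\tau$ does not depend on $p$. This map is never a nontrivial translation. Otherwise, as the residue characteristic is $0$, its iterates would produce infinitely many disjoint balls of the same positive mass.

Taking $p=\tau_2(0)$ shows that $\bar b_{\tau_2}\ne1$. Now take $p=\tau_1(0)$. Then $\tau_2$ acts by $\xi\mapsto\bar b_{\tau_2}\xi$, and $\tau_1$ acts by $\xi\mapsto\bar b_{\tau_1}\xi+1$. Their commutator is a nontrivial translation, which is impossible. This proves Theorem 6 for non-exceptional $f$. ∎

## 5. Power maps and Chebyshev maps

Put $\pi(u)=u+1/u$. For $r\in\overline{\mathbb Q}(u)$, let $\eta_0(r)$ be the limit of the Weil height $h(y)$, where $\pi(y)=r(\zeta)$ and $\zeta$ is a root of unity whose order tends to infinity. The limit exists by equidistribution.

The next proof uses the $p$-adic closeness of $p$-th roots of unity to $1$, as in work of Amoroso and David [AD].

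**Lemma 8.** *If $r$ is not of the form $\pi(\alpha u^m)$ with $m\in\mathbb Z$, then $\eta_0(r)\ge1/70$.*

*Proof.* We use induction on $\deg r$. Let $\omega$ be a primitive cube root of unity. At each place above $3$, the Gauss norm of $r(\omega u)/r(u)-1$ is at most $|1-\omega|=3^{-1/2}$. So for $\zeta$ of large prime order, at every place above $3$,
$$|r(\omega\zeta)-r(\zeta)|\le3^{-1/2}|r(\zeta)|.$$
Write $r(\zeta)=\pi(y)$ and $r(\omega\zeta)=\pi(y')$. Put $\gamma_1=y'/y$ and $\gamma_2=yy'$. We claim that
$$[\gamma_1,1]\,[\gamma_2,1]\le3^{-1/2}.$$
Inverting $y$ or $y'$ does not change the left side. So we may assume that $|y|=|y'|=\max(1,|r(\zeta)|)$. The claim then follows from $\pi(y)-\pi(y')=(y-y')(1-1/(yy'))$.

Thus at each place above $3$, some $\gamma_i$ satisfies $|\gamma_i-1|\le3^{-1/4}$. Cubing twice gives $|\gamma_i^9-1|\le3^{-7/4}$. If neither $\gamma_i^9$ equals $1$, Liouville's inequality gives
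$$\tfrac74\log3\le9h(\gamma_1)+9h(\gamma_2)+2\log2\le18(h(y)+h(y'))+2\log2 .$$
If this happens for infinitely many $\zeta$, then $36\eta_0(r)\ge\frac74\log3-2\log2>0.53$, and we are done.

Otherwise there are an algebraic function $y$ and a ninth root of unity $\xi$ such that $r(u)=\pi(y)$ and $r(\omega u)=\pi(\xi y)$ identically. There are two cases.

* If $\xi=1$, then $r(u)=r_1(u^3)$ for a rational function $r_1$.
* If $\xi\ne1$, then $(\xi-\xi^{-1})y=r(\omega u)-\xi^{-1}r(u)$. So $y$ is rational, and $y(\omega u)=(\xi y(u))^{\pm1}$. The minus sign, iterated three times, would make $y$ constant. Hence $y=u^iy_1(u^3)$ with $y_1(0)\ne0,\infty$. Put $r_1=\pi\circ y_1$.

In both cases $r_1$ has smaller degree, is not of the excluded form, and satisfies $\eta_0(r_1)=\eta_0(r)$. The induction hypothesis applies. ∎

If $f=z^{\pm d}$, take $r=\pi\circ g$. Then $\eta=\eta_0(r)$ by Lemma 3, and the excluded form means that $(f,g)$ is a monomial pair.

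If $f$ is a $\pm$Chebyshev polynomial with Julia set $[-2,2]$, take $r=g\circ\pi$. Then $\eta=2\eta_0(r)$. In the excluded case, $r(1/u)=r(u)$ forces $\alpha=\pm1$, so that $\eta=0$.

Since $\mathcal H(f)\le C$ for these maps, Theorem 6 holds for them.

## 6. Lattès maps

By [M, Theorem 3.1], there are an elliptic curve $E$ and a cyclic group $\Theta\subset\operatorname{Aut}(E,0)$ of order $q\in\{2,3,4,6\}$ such that $f$ is induced through $\pi:E\to E/\Theta=\mathbb P^1$ by an isogeny followed by a torsion translation.

Let $\bar N$ be $\mathcal O([0])$ with its canonical adelic metric, and put $m=c_1(\bar N)$. We work with adelic $\mathbb Q$-line bundles and divide intersection numbers by $[K:\mathbb Q]$. Then $\pi^*\bar L=q\bar N$, $\pi^*\mu=qm$ and $\bar N^2=0$.

We use the arithmetic Hodge index theorem [YZ]: *on a smooth projective curve, the intersection form is negative semidefinite on integrable adelic line bundles that have degree zero on every geometric component.* Its use on a fibre product below is in the spirit of the lower bounds of Zhang and de Jong for the self-intersection of the dualizing sheaf.

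### 6.1. An auxiliary line bundle

Let $X$ be the normalization of $\{(u,w)\in E^2:\pi(w)=g(\pi(u))\}$; it may be disconnected. The map $u:X\to E$ is a $\Theta$-cover, and $w:X\to E$ has degree $qD$.

*The cover $u$ is ramified.* Suppose it is not. Then a component of $X$ has genus one, so its image in $E^2$ is a coset $E'+b$ of an elliptic curve dominating both factors. Let $\zeta$ generate $\Theta$. The group $\Theta^2$ permutes the components, and $1\times\Theta$ does so transitively. So some $(\zeta,\zeta')$ preserves $E'+b$.

Its action on the tangent line of $E'$ shows that $\zeta'=\zeta$. Then $(\zeta-1)b\in E'$, so $E'+b$ is a torsion coset. Thus $g$ maps $\operatorname{Prep}(f)=\pi(E_{\rm tors})$ into itself. Lemma 3 gives $\eta=0$, contrary to the hypothesis.

Let $t\in E$ have large prime order. Let $X_t$ be the normalization of
$$\{(p_1,p_2)\in X^2:u(p_2)=u(p_1)+t\}.$$
The subscripts $1,2$ denote pullback by the two projections to $X$. Put
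$$\bar N_i=w_i^*\bar N,\qquad \bar P=(w_1+w_2)^*\bar N-\bar N_1-\bar N_2 .$$

*The bundle $P$ has degree zero on every component.* Let $I\ne1$ be the inertia group of $u$ over a branch point $u_0$. As $t$ has large order, $u_0+t$ is not a branch point. So $I\times1$ fixes every point of $X_t$ over $u_0$, and hence preserves every component. On a component, $\deg P$ is biadditive in $(w_1,w_2)$, and it is unchanged when $w_1$ is replaced by $\zeta w_1$ with $\zeta\in I$. Since $\sum_{\zeta\in I}\zeta=0$, it vanishes.

The parallelogram law gives $(w_1\pm w_2)^*\bar N=\bar N_1+\bar N_2\pm\bar P$. Every pullback of $\bar N$ has square zero. Hence $-\bar P^2=2\bar N_1\bar N_2=-(\bar N_1-\bar N_2)^2$.

Now $\bar N_i-Du_i^*\bar N$ is the trivial bundle with metric given by $q^{-1}\Psi\circ\pi\circ u_i$. Also $u_1^*\bar N=u_2^*\bar N$, because $t$ is torsion. By Lemma 3,
$$-\bar P^2\le CD\eta.\tag{17}$$

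### 6.2. Local test functions

Consider the places that are archimedean or have $|j(E)|_v>1$. Let $\mathbb T$ be $E(\mathbb C)$ in the first case, and the circle skeleton of the Tate curve in the second. In the second case we extend functions on $\mathbb T$ by the retraction. The measure $m$ is the Haar probability measure of $\mathbb T$.

Scale the flat metric on $\mathbb T$ so that $\mathcal D(\psi)=\int|\nabla\psi|^2dm$. Let $1/s_v$ be the first nonzero eigenvalue of its Laplacian. At archimedean places $s_v\asymp1+\log^+|j(E)|_v$, and at the others $s_v=\log|j(E)|_v/(4\pi^2)$. Therefore
$$s:=\sum_v n_vs_v\ge c(1+h(j(E)))\ge c\mathcal H(f).$$
The last step holds because, up to conjugacy and finitely many exceptions, the Lattès maps of degree $d$ lie in finitely many families over the Legendre line.

Let $w'=dw/du$. At an archimedean place this is the complex derivative. At a Tate place it is the ratio of the slopes of the retractions of $w$ and $u$ along $u^{-1}(\mathbb T)$. In both cases $w'\in L^2(u^*m)$.

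**Lemma 9.** *There is an absolute constant $\epsilon>0$ with the following property. If $\|\rho\|_v^2\le\epsilon Ds_v$, then some real test function $\phi$ on $X_v^{\rm an}$ satisfies*
$$|\phi|\le C,\qquad \mathcal D(\phi)\le CD/s_v,\qquad \Big|\int\phi\,w'\,d(u^*m)\Big|\ge c\sqrt D .$$

*Proof.* Sum the real parts of the $\Theta$-translates of a nontrivial character of least frequency, and normalize. This gives a $\Theta$-invariant eigenfunction $a$ on $\mathbb T$ with $\int a^2dm=1$. Its derivatives of order $i\le2$ are bounded by $Cs_v^{-i/2}$. Write $a=a_0\circ\pi$, and put
$$A=a_0\circ g\circ\pi,\qquad m'=\frac{(g\circ\pi)^*\mu}{qD},\qquad \Omega^2=D/s_v .$$
Then $\Delta A=-\Omega^2A\,m'$, $\int A^2dm'=1$ and $\mathcal D(A)=\Omega^2$.

By hypothesis, $\|m'-m\|_v\le\sqrt\epsilon/\Omega$. So if $|\psi_i|\le C$ and $\mathcal D(\psi_i)\le\Omega^2$ for $i=1,2$, then
$$\int\psi_1\psi_2\,d(m'-m)=O(\sqrt\epsilon).\tag{18}$$
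In particular, $\int A^2dm\ge3/4$ for small $\epsilon$.

Let $A_0$ be obtained from $A|_{\mathbb T}$ by running the heat flow for time $\Omega^{-2}$. Since $\mathcal D(A)=\Omega^2$, the eigenvalues greater than $2\Omega^2$ contribute at most $1/2$ to $\int A^2dm$. Hence $\int AA_0\,dm\ge e^{-2}/4$. By (18), for small $\epsilon$,
$$\int\nabla A\cdot\nabla A_0\,dm=\mathcal D(A,A_0)=\Omega^2\int AA_0\,dm'\ge c\Omega^2 .$$
So for some constant unit vector field $\partial$, the function $\psi=\Omega^{-1}\partial A_0$ satisfies $\int\psi\,\partial A\,dm\ge c\Omega$. The gradient estimates for the heat kernel of a flat torus give $|\psi|\le C$ and $\mathcal D(\psi)\le C\Omega^2$.

On $X$ we have $A\circ u=a\circ w$. By the chain rule, some constant unit vector field $\partial'$ satisfies
$$\Big|\int\psi(u)\,(\partial'a)(w)\,w'\,d(u^*m)\Big|\ge c\Omega .$$
Take $\phi=\sqrt{s_v}\,\psi(u)\,(\partial'a)(w)$. It is smooth, or piecewise smooth on a finite graph. It is bounded, and the product rule together with $\deg w=qD$ gives $\mathcal D(\phi)\le C\Omega^2$. ∎

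### 6.3. The gap

We may assume that $\eta\le\epsilon s/4$. Let $\Sigma$ be the set of places where Lemma 9 applies. By Lemma 3, $\sum_{v\in\Sigma}n_vs_v\ge s/2$.

At each of these places, if $t$ has large prime order,
$$c_1(\bar P)=2\operatorname{Re}(w_1'\overline{w_2'})\,u_1^*m.\tag{19}$$
This is immediate at archimedean places.

At a Tate place, the pullback of $m$ by a map to $E$ has density $(\text{slope})^2/\log|j(E)|_v$ along edges, and slopes are additive in the map. This gives (19) on $u_1^{-1}(\mathbb T)$. The finite graph $u(w^{-1}(\mathbb T))$ meets only finitely many components of $E^{\rm an}\setminus\mathbb T$. These components are cosets of the formal group, so a point $t$ of large prime order translates none of them to itself or to another one. Thus off $u_1^{-1}(\mathbb T)$ one of the two slopes vanishes, and (19) holds everywhere.

Put $W=u_*(\phi w')\in L^2(\mathbb T)$. By (19),
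$$\int\phi_1\phi_2\,c_1(\bar P)=2\operatorname{Re}\int W(x)\overline{W(x+t)}\,dm(x).$$
The right side is a continuous function of the image of $t$ in $\mathbb T$. As the prime $n$ tends to infinity, its average over $t\in E[n]\setminus\{0\}$ tends to $2|\int W\,dm|^2\ge cD$.

Extend $K$ by $E[n]$, and use the same function $\phi$ at all places above $v$. The average is the same at each of them. So for large $n$, some $t$ satisfies
$$\sum_{v\in\Sigma}n_v\int s_v\phi_1\phi_2\,c_1(\bar P)\ge cDs,\qquad \sum_{v\in\Sigma}n_v\,\mathcal D(s_v\phi_1\phi_2)\le CDs .$$
The functions $s_v\phi_1\phi_2$, extended by $0$ at the other places, define an integrable metric on the trivial bundle. By the Hodge index theorem, Cauchy–Schwarz applies to this bundle and $\bar P$. It gives
$$(cDs)^2\le(-\bar P^2)\cdot CDs.$$
With (17), we obtain $\eta\ge cs\ge c\mathcal H(f)$. This completes the proof of Theorem 6. ∎

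## 7. Proofs of the main theorems

**Proof of Theorem B.** By Lemma 3, $\eta>0$. Theorem 6 and Lemma 3 give $D\langle f,g\rangle\ge\eta/3\ge c\mathcal H(f)$. Since $H\le C\mathcal H(f)$, Proposition 5 applies with $\gamma$ depending only on $d$. ∎

**Proof of Theorem A.** Suppose that $f$ and $g$ share $N>C(d)D\log D$ preperiodic points, where $C(d)\ge2$ is as in Theorem B. In particular, $N>2$.

If $(f,g)$ is a monomial pair $(z^{\pm d},\alpha z^{\pm D})$, then some root of unity is preperiodic for $g$. This forces $\alpha$ to be a root of unity. Then $\operatorname{Prep}(f)=\operatorname{Prep}(g)$ and $\mu_f=\mu_g$.

If $f$ and $g$ are defined over $\overline{\mathbb Q}$ and do not form a monomial pair, Theorem B gives $\operatorname{Prep}(f)=\operatorname{Prep}(g)$. Lemma 3 then gives $\eta=0$ and $\mu_f=\mu_g$.

In general, spread out $f$, $g$ and the $N$ points over an irreducible variety $V$ defined over $\overline{\mathbb Q}$. Shrink $V$ so that the degrees are constant and the points remain distinct. The preperiodicity relations persist, so the two equilibrium measures agree at every point of $V(\overline{\mathbb Q})$. This set is dense in $V(\mathbb C)$, and equilibrium measures vary continuously. Hence $\mu_f=\mu_g$.

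For a pair that is not monomial, $\mu_f=\mu_g$ implies $\operatorname{Prep}(f)=\operatorname{Prep}(g)$. For non-exceptional maps this is the theorem of Levin and Przytycki [LP]; see also [Y, Theorem 1.7]. If one map is exceptional, then so is the other, of the same type, by Zdunik's characterization of exceptional maps through their measures [Z]. Two power maps with the same measure form a monomial pair. In the Chebyshev and Lattès cases, the density of the measure determines the orbifold, and hence the preperiodic points. ∎
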